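# On the algebraic independence of values of the Weierstrass functions ℘ and ζ

Claude

*Autonomous unpublished manuscript*

**Abstract.** An analogue of the Lindemann–Weierstrass theorem is proved for the functions $\wp$ and $\zeta$ of a lattice with algebraic invariants and complex multiplication. It is shown that the $2n$ numbers $\wp(\alpha_i)$, $\zeta(\alpha_i)$ are algebraically independent whenever the algebraic numbers $\alpha_1,\dots,\alpha_n$ are linearly independent over the field of multiplications. In particular, $\zeta$ has a transcendental value at every nonzero algebraic point. A corresponding result is obtained in any dimension, along the eigendirections of a simple abelian variety with complex multiplication.

---

**1.** According to the Lindemann–Weierstrass theorem, the exponentials of algebraic numbers that are linearly independent over $\mathbb Q$ are algebraically independent. Its elliptic counterpart has been studied since Schneider [1] proved that a function $\wp$ with algebraic invariants is transcendental at nonzero algebraic points. After work of Chudnovsky [2], Philippon [3] and Wüstholz [4] proved in 1983 that, in the case of complex multiplication, $\wp(\alpha_1),\dots,\wp(\alpha_n)$ are algebraically independent if the algebraic numbers $\alpha_i$ are linearly independent over the field of multiplications.

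It is expected that the numbers $\zeta(\alpha_i)$ can be added to this list. This is part of Conjecture 2.3 of Bertolin and Waldschmidt [5], which follows from the Grothendieck–André period conjecture. The theorems of Lindemann–Weierstrass and Philippon–Wüstholz are the two cases listed there as known. Even the transcendence of $\zeta(r)$ for all rational $r\ne0$, a problem mentioned by Masser, has remained open. Senthil Kumar [6] proved it for all positive rational $r$ with at most one exception. (The recent preprint [7] concerns the joint independence of values of $\exp$ and $\wp$, and is not used here.)

We prove the algebraic independence of all $2n$ numbers $\wp(\alpha_i),\zeta(\alpha_i)$ for every lattice with algebraic invariants and complex multiplication. This also settles Masser's problem for these lattices. The argument extends to abelian varieties with complex multiplication. Lattices without complex multiplication are not covered.

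The proof uses the fact that for half of the primes the Taylor coefficients of our functions have almost no denominators. This compensates exactly for the order of growth being two rather than one. Such divisibility at supersingular primes is well known [9]. Its use in transcendence arguments is due to the Chudnovskys [10] and Bost [11], and sets of primes of a given density were treated by Herblot [12]. Our choice of degrees is that of Siegel's method [8], and we use an interpolation determinant [13] with a filtration as in [11]. The plan of deducing algebraic independence from a bound for algebraic approximations follows Roy and Waldschmidt [14]. The approximations themselves will be supplied by a theorem of Zhang [15].

**2.** We first collect the necessary facts about algebraic groups. All number fields lie in $\overline{\mathbb Q}\subset\mathbb C$. For a prime $\mathfrak p$ of a number field $k$ above $p$, we put
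$$|p|_{\mathfrak p}=1/p,\qquad n_{\mathfrak p}=[k_{\mathfrak p}:\mathbb Q_p]/[k:\mathbb Q].$$
The absolute logarithmic Weil height is denoted by $h$. The transcendence degree of a complex point of a variety over $\overline{\mathbb Q}$ is the dimension of its Zariski closure over $\overline{\mathbb Q}$.

An abelian variety $B$ of dimension $d$ over $\overline{\mathbb Q}$ has a universal extension $\widetilde B$ by a vector group. It has dimension $2d$. Its periods span its Lie algebra over $\mathbb C$, so it has no nonzero homomorphism to $\mathbb G_a$. For an elliptic curve $E$ with period lattice $\Omega$ and algebraic invariants,
$$\widetilde E(\mathbb C)=\mathbb C^2/\{(\omega,-\eta(\omega)):\omega\in\Omega\},\qquad \zeta(z+\omega)=\zeta(z)+\eta(\omega).$$
In the coordinates $(z,w)$ on $\mathbb C^2$, the algebraic tangent vectors are those with algebraic coordinates. The function field of $\widetilde E$ over $\overline{\mathbb Q}$ is generated by
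$$\wp(z),\qquad \wp'(z),\qquad w+\zeta(z) \tag{1}$$
(see [16], and [5, §2]).

More generally, let $G$ be a commutative algebraic group of dimension $g\ge1$ over $k$ which is an extension of an abelian variety $A$ by a vector group $V$. Let $e$ be its neutral element, $u$ a $k$-rational tangent vector at $e$, and $\partial$ the corresponding invariant vector field. We put $\theta=\exp u$ and assume the following.

**(A)** *Over $\mathbb C$, there is no nonzero homomorphism $G\to\mathbb G_a$, and the image of $u$ in $\operatorname{Lie}A$ is tangent to no proper abelian subvariety.*

*Coordinates.* Choose an affine open set $A_0\subset A$, defined over $k$, which contains the images of $e$ and $\theta$. A $V$-torsor over an affine variety is trivial, so the inverse image of $A_0$ is $G_0\simeq A_0\times V$. Take generators of $k[A_0]$, which we call coordinates of the first kind, and linear coordinates on $V$, which we call coordinates of the second kind.

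Denote them all by $x_1,\dots,x_m$, numbered so that $x_1,\dots,x_g$ are algebraically independent. They identify $G_0$ with a closed subvariety of $\mathbb A^m$. Since $\partial$ commutes with translations by $V$,
$$\partial x_j\in k[A_0]\qquad(1\le j\le m). \tag{2}$$
The functions $f_j(z)=x_j(\exp zu)$ are meromorphic on $\mathbb C$, with Taylor coefficients $(\partial^sx_j)(e)/s!\in k$ at the origin. We write $f=(f_1,\dots,f_m)$, so that $f(1)=\theta$.

*Growth.* In a suitable projective embedding, the exponential map of a commutative algebraic group is given by entire functions of at most second order and finite type [16]. Each $x_j$ is regular at $e$. Hence there is an entire function $\Theta$ with $\Theta(0)=1$ such that the products $\Theta f_j$ are entire and
$$|\Theta(z)|,\ |\Theta(z)f_j(z)|\le \exp\big(c_0(1+|z|^2)\big). \tag{3}$$
For an elliptic curve this comes down to the fact that $|\sigma(z)|^2$ is a doubly periodic function multiplied by the exponential of a real quadratic form (see, for example, [17, (20)]). Applying the same statement to the conjugate groups, we obtain (3) for the conjugates of the series $f_j$ under every embedding of $k$, each with its own $\Theta$.

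*Addition.* The rational functions $x_j(y+q)$ on $G_0\times G_0$ are regular at $(\theta,e)$. Thus there are polynomials $U_0,\dots,U_g\in k[y,q]$ such that
$$U_0(\theta,e)\ne0,\qquad U_0(y,q)\,x_j(y+q)=U_j(y,q)\quad(1\le j\le g) \tag{4}$$
whenever $y$, $q$ and $y+q$ lie in $G_0$. Let $c_1\ge1$ be an integer bounding their degrees.

*Multiplicities.* The curve $(z,\exp zu)$ is Zariski dense in $\mathbb G_a\times G$. Indeed, its closure $H$ is a connected algebraic subgroup, and it maps onto $A$ by (A). The quotient of $G$ by the projection of $H$ is therefore a vector group, which is trivial by (A). If $H$ were proper, it would now be the graph of a nonzero homomorphism $G\to\mathbb G_a$.

Philippon's zero estimate [18, Théorème 2.1], applied at a single point of this dense one-parameter subgroup, gives the following. If $Q\in\mathbb C[z,x]$ has degree at most $L\ge1$ in $z$ and total degree at most $b\ge1$ in $x$, and does not vanish identically on $\mathbb C\times G_0$, then
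$$\operatorname{ord}_{z=0}Q(z,f(z))\le c_2Lb^g. \tag{5}$$

Here and below, $c_0,c_1,\dots$ are positive constants depending only on $G$, $u$, $k$ and the choices just made.

**3.** We can now formulate the main result.

**Assertion 1.** *Let $\Omega$ be a lattice with algebraic invariants $g_2,g_3$ and with complex multiplication by an imaginary quadratic field $F$. Let $\alpha_1,\dots,\alpha_n$ be algebraic numbers linearly independent over $F$. Then the $2n$ numbers*
$$\wp(\alpha_1),\dots,\wp(\alpha_n),\qquad \zeta(\alpha_1),\dots,\zeta(\alpha_n)$$
*are defined and are algebraically independent over $\mathbb Q$.*

This is the one-dimensional case of the next statement.

**Assertion 2.** *Let $B$ be an abelian variety of dimension $d$ over $\overline{\mathbb Q}$ for which $F=\operatorname{End}(B)\otimes\mathbb Q$ is a field of degree $2d$. Let $\xi\ne0$ be an algebraic tangent vector of $B$ at the origin on which $F$ acts through an embedding $\iota:F\to\overline{\mathbb Q}$. Let $\alpha_1,\dots,\alpha_n\in\overline{\mathbb Q}$ be linearly independent over $\iota(F)$, and let $u_i\in\operatorname{Lie}\widetilde B$ be algebraic vectors lying over $\alpha_i\xi$. Then the point $(\exp u_1,\dots,\exp u_n)$ of $\widetilde B^{\,n}$ has transcendence degree $2dn$.*

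To obtain Assertion 1, take $B=E$ and $u_i=(\alpha_i,0)$. The resulting point lies on no proper subvariety of $\widetilde E^{\,n}$ defined over $\overline{\mathbb Q}$, and it remains to evaluate the functions (1) at it.

Complex multiplication will be used only through one property. The vector field $\partial$ induces an invariant vector field $\bar\partial$ on $A$, which can be reduced modulo almost every prime $\mathfrak p$ of $k$. Let $S$ be the set of those $\mathfrak p$ for which the reduction satisfies $\bar\partial^{\,p}=0$. The property is

**(B)** $\displaystyle\quad \sum_{\mathfrak p\in S,\ p\le X}n_{\mathfrak p}\frac{\log p}{p}\ \ge\ \Big(\frac12-o(1)\Big)\log X\qquad(X\to\infty).$

Note that (A) and (B) are preserved when $k$ is replaced by a finite extension.

**Assertion 3.** *If (A) and (B) hold, then $\theta=\exp u$ has transcendence degree $g=\dim G$.*

Let us deduce Assertion 2. Take $G=\widetilde B^{\,n}$, $A=B^n$ and $u=(u_1,\dots,u_n)$. Since $B$ is simple, every proper abelian subvariety of $B^n$ lies in the kernel of a nonzero homomorphism $(\gamma_1,\dots,\gamma_n):B^n\to B$. If $(\alpha_1\xi,\dots,\alpha_n\xi)$ were tangent to it, we would have $\sum\iota(\gamma_i)\alpha_i=0$. This is excluded, so (A) holds.

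To verify (B), choose an endomorphism $\gamma$ which generates $F$. Put $\lambda=\iota(\gamma)$, and let $\chi$ be the characteristic polynomial of $d\gamma$ on $\operatorname{Lie}B$. Take $k$ Galois over $\mathbb Q$ and large enough for all these data to be defined over it. The number $\lambda$ has $2d$ conjugates, whereas $\chi$ has degree $d$. Therefore the set
$$\mathcal C=\{\varphi\in\operatorname{Gal}(k/\mathbb Q):\chi(\varphi\lambda)\ne0\}$$
contains at least half of the Galois group.

In characteristic $p$, the differential of a homomorphism commutes with taking $p$th powers of invariant vector fields. Thus, for almost every $\mathfrak p$,
$$d\gamma(\xi^p)=(\lambda\xi)^p=\lambda^p\xi^p=\varphi_{\mathfrak p}(\lambda)\,\xi^p\pmod{\mathfrak p},$$
where $\varphi_{\mathfrak p}$ is the Frobenius element. If $\varphi_{\mathfrak p}\in\mathcal C$, then, with finitely many exceptions, $\varphi_{\mathfrak p}(\lambda)$ is not an eigenvalue of $d\gamma$ modulo $\mathfrak p$. In that case $\xi^p=0$, and hence $(\alpha_i\xi)^p=0$ for all $i$. This means that $\mathfrak p\in S$.

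The primes above an unramified $p$ have equal weights $n_{\mathfrak p}$, and their Frobenius elements are evenly distributed over one conjugacy class. Chebotarev's theorem therefore gives
$$\sum_{\varphi_{\mathfrak p}\in\mathcal C,\ p\le X}n_{\mathfrak p}\frac{\log p}{p}\ \sim\ \frac{|\mathcal C|}{[k:\mathbb Q]}\log X,$$
and (B) follows. It remains to prove Assertion 3, which is done in the next two sections.

**4.** In this section we show that an algebraic point of $G$ cannot have too many conjugates close to $\theta$.

We begin with the denominators. Fix an integer $b\ge1$. We shall find numbers $d_{\mathfrak p}(s)\ge1$, almost all equal to $1$ for each $s$, with two properties. First, the coefficients of $z^0,\dots,z^s$ in any monomial of degree at most $b$ in $f_1,\dots,f_m$ have $\mathfrak p$-adic absolute value at most $d_{\mathfrak p}(s)$. Second,
$$\sum_{\mathfrak p}n_{\mathfrak p}\log d_{\mathfrak p}(s)\le\Big(\frac12+o(1)\Big)s\log s\qquad(s\to\infty,\ b\text{ fixed}). \tag{6}$$

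Take a sufficiently divisible integer $N$, divisible in particular by the ramified primes, and put $\mathcal O=\mathcal O_k[1/N]$. Then $A$ extends to an abelian scheme over $\mathcal O$, and $\bar\partial$ extends to an invariant vector field on it. The coordinates of the first kind generate over $\mathcal O$ the ring $\mathcal R$ of an affine open subscheme. By (2), we may also assume that $\partial x_j\in\mathcal R$ and $x_j(e)\in\mathcal O$ for all $j$. There are three cases.

(i) Let $\mathfrak p\mid N$. After the $x_j$ and $\partial$ are multiplied by suitable fixed integers, the ring $\mathcal O_k[x_1,\dots,x_m]$ is stable under $\partial$ and has integral values at $e$. Since $|s!|_{\mathfrak p}^{-1}\le p^{s/(p-1)}$, we can take $\log d_{\mathfrak p}(s)=O(s+b)$. These finitely many primes contribute $O(s)$ to (6).

(ii) Let $\mathfrak p\nmid N$, and suppose that $\mathfrak p\notin S$ or $p>s$. All derivatives of our monomials at the origin are integral at $\mathfrak p$, so we take $d_{\mathfrak p}(s)=|s!|_{\mathfrak p}^{-1}$. This is $1$ for $p>s$. By (B) and Mertens' theorem, the total contribution is at most
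$$s\sum_{\mathfrak p\notin S,\ p\le s}n_{\mathfrak p}\frac{\log p}{p-1}\le\Big(\frac12+o(1)\Big)s\log s.$$

(iii) Let $\mathfrak p\nmid N$, $\mathfrak p\in S$ and $p\le s$. After localization of $\mathcal O$ at $\mathfrak p$ we have $\partial^p\mathcal R\subset p\mathcal R$. Hence $\partial^r\mathcal R\subset p^{\lfloor r/p\rfloor}\mathcal R$ for all $r$. On the other hand,
$$\operatorname{ord}_p(r!)-\lfloor r/p\rfloor\le\frac{r}{p(p-1)}.$$
It follows that for $\phi\in\mathcal R$ the $r$th Taylor coefficient of $\phi(\exp zu)$ has absolute value at most $\rho^r$, where $\rho=p^{1/(p(p-1))}$. For a coordinate of the second kind, $f_j'$ is a series of this form. Its primitive $f_j$ has an integral constant term, and its $r$th coefficient is bounded by $r\rho^r$ for $r\ge1$. We can therefore take $d_{\mathfrak p}(s)=s^b\rho^s$. There are $O(s/\log s)$ primes up to $s$, and $\sum_p\log p/(p(p-1))$ converges. So the total contribution is $O(s)$ for fixed $b$.

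This proves (6).

Now let $y\in G_0(\overline{\mathbb Q})$ be a point with $U_0(y,e)\ne0$, and put $K=k(y)$. No bound is imposed on the degree of $K$. For $W\ge0$ define
$$\nu(y,W)=\frac{\#\{\tau:K\to\mathbb C\ :\ \tau|_k=\mathrm{id},\ |\tau y-\theta|\le e^{-W}\}}{[K:k]}, \tag{7}$$
where $|\cdot|$ is the Euclidean norm on $\mathbb C^m$.

Fix an integer $D\ge1$, let $L$ be a large even integer, and put
$$M=LD^g,\qquad T=M/2,\qquad R=\sqrt L,\qquad b=c_1gD.$$
The letter $C$ will denote various constants that may depend on $D$, but not on $L$ or $y$.

Let $\mathcal P$ be the $M$-dimensional $K$-space with basis
$$z^lx_1^{\lambda_1}\cdots x_g^{\lambda_g},\qquad 0\le l<L,\quad 0\le\lambda_j<D.$$
With $P\in\mathcal P$ we associate two power series,
$$F_P(z)=P(z,f(z)),\qquad H_P(y,z)=U_0^{\,gD}\,P\Big(1+z,\frac{U_1}{U_0},\dots,\frac{U_g}{U_0}\Big),$$
where $U_j$ stands for $U_j(y,f(z))$. The second expression is a polynomial of degree less than $L$ in $z$, and of degree at most $b$ in $y$ and in $f(z)$.

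If $P\ne0$, the function $U_0(y,q)^{gD}P(1+z,x(y+q))$ of $(z,q)$ is not identically zero. Indeed, $U_0(y,e)\neq0$, the functions $x_1,\dots,x_g$ are algebraically independent, and translation by $y$ is an automorphism of the variety $G$. Hence (4) and (5) give
$$\operatorname{ord}_{z=0}H_P(y,z)\le c_2Lb^g\le c_3M, \tag{8}$$
where $c_3\ge1$. It is essential that $c_3$ does not depend on $D$.

We construct subspaces $\mathcal P=\mathcal P_1\supset\dots\supset\mathcal P_{M+1}=0$ and linear forms $\ell_1,\dots,\ell_M$ on $\mathcal P$ by steps of two types.

- If $\mathcal P_i$ contains a $P$ with $\operatorname{ord}F_P<T$, let $s_i$ be the least such order, and let $\ell_i(P)$ be the coefficient of $z^{s_i}$ in $F_P$.
- Otherwise, let $s_i$ be the least order of $H_P(y,z)$ for $P\in\mathcal P_i$, and let $\ell_i(P)$ be the coefficient of $z^{s_i}$ in $H_P(y,z)$.

In both cases $\ell_i$ is nonzero on $\mathcal P_i$, and we put $\mathcal P_{i+1}=\mathcal P_i\cap\ker\ell_i$. In steps of the first type the numbers $s_i<T$ strictly increase, so there are at least $M-T=T$ steps of the second type. By (8), all $s_i$ are at most $c_3M$.

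The determinant $\Delta$ of the forms $\ell_i$ in the monomial basis is a nonzero element of $K$. We estimate it at every place. Write $\|y\|_w=\max(1,|y_1|_w,\dots,|y_m|_w)$, and similarly $\|\tau y\|$ for a complex embedding $\tau$.

At a finite place $w$ above $\mathfrak p$, the ultrametric inequality gives
$$|\Delta|_w\le\prod_{i=1}^M\Big(d_{\mathfrak p}(s_i)\,\beta_{\mathfrak p}^{\,gD}\,\|y\|_w^b\Big). \tag{9}$$
Here $\beta_{\mathfrak p}$ is the maximum of $1$ and the absolute values of the coefficients of the $U_j$. It equals $1$ for almost all $\mathfrak p$.

Let $\tau:K\to\mathbb C$ be any embedding. Extend scalars by $\tau$, and declare the monomials orthonormal. Choose an orthonormal basis $P_1,\dots,P_M$ with $P_i\in\mathcal P_i\otimes_\tau\mathbb C$. In this basis the matrix of our forms is triangular, so
$$|\tau\Delta|=\prod_{i=1}^M|\ell_i(P_i)|. \tag{10}$$
According to the type of step $i$, let $\Phi_i$ be $\Theta^bF_{P_i}$ or $\Theta^bH_{P_i}(\tau y,z)$, formed with the conjugate data. This function is entire and vanishes at the origin to order at least $s_i$. Since $\Theta(0)=1$, its coefficient of $z^{s_i}$ is $\ell_i(P_i)$. As $R^2=L$, (3) yields
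$$|\Phi_i(z)|\le e^{CL}R^L\|\tau y\|^b\qquad(|z|\le R). \tag{11}$$
By Cauchy's inequality,
$$|\ell_i(P_i)|\le e^{CL}R^{L-s_i}\|\tau y\|^b. \tag{12}$$

This estimate can be improved if step $i$ is of the second type and
$$\tau|_k=\mathrm{id},\qquad |\tau y-\theta|\le R^{-(c_3+1)M}. \tag{13}$$
Consider the entire function $\Psi_i(z)=\Theta(z)^bH_{P_i}(\theta,z)$. Since $\theta+\exp zu=\exp((1+z)u)$, it follows from (4) that
$$\Psi_i(z)=\Theta(z)^b\,U_0(\theta,f(z))^{gD}\,F_{P_i}(1+z).$$
The product of the first two factors is entire, and $\operatorname{ord}F_{P_i}\ge T$. Thus $\Psi_i$ has a zero of order at least $T$ at $z=-1$. Also, $H_{P_i}$ is a polynomial of degree at most $b$ in its first argument, and $\tau y$ is within distance $1$ of $\theta$. Therefore
$$|\Phi_i(z)-\Psi_i(z)|\le|\tau y-\theta|\,e^{CL}R^L\qquad(|z|\le R).$$
The residue theorem gives
$$\ell_i(P_i)=\frac1{2\pi\sqrt{-1}}\left(\oint_{|z|=R}\frac{\Phi_i(z)\,dz}{z^{s_i+1}(z+1)^T}-\oint_{|z+1|=1/2}\frac{(\Phi_i(z)-\Psi_i(z))\,dz}{z^{s_i+1}(z+1)^T}\right).$$
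The two terms are bounded, respectively, by
$$e^{CL}\,2^T R^{L-s_i-T}\qquad\text{and}\qquad e^{CL}\,2^{s_i+T}R^L|\tau y-\theta|.$$
Since $s_i+T\le(c_3+1)M$, we obtain from (13)
$$|\ell_i(P_i)|\le e^{CL}R^{L-s_i-T}. \tag{14}$$

Suppose that $W\ge(c_3+1)M\log R$. Then at least $\nu(y,W)[K:k]$ embeddings satisfy (13), and for each of them (14) holds for at least $T$ indices. We insert (9), (10), (12) and (14) into the product formula and obtain
$$\frac{\nu(y,W)}{[k:\mathbb Q]}\,T^2\log R\le M\big(L\log R+b\,h(y)+CL\big)+\sum_{i=1}^M\Big(\sum_{\mathfrak p}n_{\mathfrak p}\log d_{\mathfrak p}(s_i)-s_i\log R\Big). \tag{15}$$

We have $s_i\le c_3D^gL$ and $\log R=\frac12\log L$. By (6), each term of the last sum is therefore bounded above by a quantity $o(L\log L)$, uniformly in $i$ and $y$, as $L\to\infty$ with $D$ fixed. This is where the value $\frac12$ in (B) is needed. Dividing (15) by $M$, we find that for $L\ge L_0(D)$
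$$\nu(y,W)\,M\log R\le4[k:\mathbb Q]\big(b\,h(y)+2L\log R\big).$$

Finally, given $W$, let $L$ be the largest even integer for which $(c_3+1)M\log R\le W$. If $W$ is sufficiently large in terms of $D$, then
$$L\ge L_0(D),\qquad W\le2(c_3+1)M\log R,\qquad L\log R\le D^{-g}W.$$
We arrive at the following result.

**Assertion 4.** *Assume (A) and (B). There is a constant $c_4$, and for each integer $D\ge1$ a number $W_0(D)$, such that*
$$W\,\nu(y,W)\le c_4\big(D\,h(y)+D^{-g}W\big) \tag{16}$$
*for all $W\ge W_0(D)$ and all $y\in G_0(\overline{\mathbb Q})$ with $U_0(y,e)\ne0$.*

**5.** We next need algebraic points which do have many conjugates near $\theta$. Their existence has nothing to do with the group.

Let $t$ be the transcendence degree of $\theta$, and let $Z\subset\mathbb P^m$ be its Zariski closure over $\overline{\mathbb Q}$. We enlarge $k$ so that it contains $\sqrt{-1}$ and $Z$ is defined over it, and we use this same field in Assertion 4. For $y\in Z(\overline{\mathbb Q})$ put
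$$\mu(y,W)=\int_0^W\nu(y,w)\,dw=\frac1{[k(y):k]}\sum_{\tau|_k=\mathrm{id}}\min\Big(W,\ \log^+\frac1{|\tau y-\theta|}\Big),$$
with $\mu(y,W)=0$ if $y$ lies at infinity.

**Assertion 5.** *There is a constant $c_5>0$ with the following property. For each integer $a\ge1$ and every $W$ sufficiently large in terms of $a$, there is a point $y\in Z(\overline{\mathbb Q})$ such that*
$$\mu(y,W)\ge a\,h(y)+c_5\,a^{-t}W. \tag{17}$$

We use the following part of Zhang's theorem on successive minima [15]. Let $\overline{\mathcal N}$ be an ample line bundle with a semipositive adelic metric on a projective variety $Z$ of dimension $t$ over a number field $k$. Then
$$\inf_{y\in Z(\overline{\mathbb Q})}h_{\overline{\mathcal N}}(y)\le\frac{\overline{\mathcal N}^{\,t+1}}{(t+1)\deg_{\mathcal N}Z}. \tag{18}$$
Here heights are absolute, and arithmetic intersection numbers are divided by $[k:\mathbb Q]$.

For $0<\varepsilon\le1$, let $\overline{\mathcal L}_\varepsilon$ be the bundle $\mathcal O(1)$ on $Z$ with the following metrics. At the complex place given by the inclusion $k\subset\mathbb C$, take the Fubini–Study metric of the Hermitian form
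$$\varepsilon^2|X_0|^2+\sum_{j=1}^m|X_j-\theta_jX_0|^2,$$
and denote its curvature form by $\omega_\varepsilon$. At the other infinite places take the usual Fubini–Study metric, and at the finite places the standard metric. All these metrics are semipositive. The distinguished place has weight $\kappa=2/[k:\mathbb Q]\le1$.

Put $\varepsilon=e^{-W}$ and, in additive notation,
$$\overline{\mathcal N}=(a-1)\overline{\mathcal L}_1+\overline{\mathcal L}_\varepsilon .$$
Its metric differs from that of $a\overline{\mathcal L}_1$ only at the distinguished place, by the factor $e^{-\psi}$, where
$$\psi(x)=\frac12\log\frac{\varepsilon^2+|x-\theta|^2}{1+|x-\theta|^2}$$
and $\psi=0$ at infinity. We have
$$0\le-\psi(x)\le\min\Big(W,\ \log^+\frac1{|x-\theta|}\Big)+1.$$
The height associated with $\overline{\mathcal L}_1$ differs from $h$ by a bounded function. Consequently,
$$h_{\overline{\mathcal N}}(y)\ge a\,h(y)-\mu(y,W)-O_a(1), \tag{19}$$
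where the last term is independent of $y$ and $W$.

By multilinearity of the intersection product,
$$\overline{\mathcal N}^{\,t+1}=a^{t+1}\overline{\mathcal L}_1^{\,t+1}+\kappa\sum_{j=0}^t\int_{Z(\mathbb C)}\psi\,\big((a-1)\omega_1+\omega_\varepsilon\big)^j\wedge(a\omega_1)^{t-j}.$$
All the measures in this sum are positive, and $\psi\le0$. Hence
$$\overline{\mathcal N}^{\,t+1}\le O_a(1)+\kappa\int_{Z(\mathbb C)\cap\{|x-\theta|\le\varepsilon\}}\psi\,\omega_\varepsilon^t. \tag{20}$$

The point $\theta$ is a smooth point of $Z$, because the singular locus is a proper closed subset defined over $\overline{\mathbb Q}$. The substitution $x=\theta+\varepsilon x'$ turns $\omega_\varepsilon$ into the usual Fubini–Study form, and as $\varepsilon\to0$ the rescaled variety converges locally to the tangent space at $\theta$. The mass of the domain of integration in (20) therefore tends to the Fubini–Study volume of the unit ball of $\mathbb C^t$, which is $2^{-t}$. On this domain $\psi\le-W+1$. Thus, for large $W$,
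$$\overline{\mathcal N}^{\,t+1}\le O_a(1)-\kappa\,2^{-t-1}W.$$

Since $\deg_{\mathcal N}Z=a^t\deg Z$, it follows from (18) and (19) that some $y\in Z(\overline{\mathbb Q})$ satisfies
$$a\,h(y)-\mu(y,W)\le-\frac{\kappa\,2^{-t-1}}{(t+1)\deg Z}\,a^{-t}W+O_a(1).$$
For large $W$ the last term is absorbed, and Assertion 5 follows.

We can now finish the proof of Assertion 3. Fix $D\ge2$, and put
$$a=\lceil c_4\,gD\log D\rceil .$$
Take $W$ very large, and let $y$ be a point satisfying (17). Then $\mu(y,W)\ge c_5a^{-t}W$, so some conjugate of $y$ over $k$ is as close to $\theta$ as we please. Since $U_0$ is defined over $k$ and $Z\cap\mathbb A^m\subset G_0$, we conclude that $y\in G_0$ and $U_0(y,e)\ne0$.

We may also assume that $D^{-g}W\ge W_0(D)$. Using $\nu\le1$ for $w\le D^{-g}W$, and (16) for larger $w$, we obtain
$$\mu(y,W)\le D^{-g}W+c_4\int_{D^{-g}W}^{W}\Big(\frac{D\,h(y)}{w}+D^{-g}\Big)dw\le a\,h(y)+(c_4+1)D^{-g}W.$$
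Comparison with (17) gives
$$c_5\,D^g\le(c_4+1)\,\lceil c_4\,gD\log D\rceil^{\,t}.$$
This holds for every $D\ge2$, with constants independent of $D$. Hence $t\ge g$, and so $t=g$. This establishes Assertion 3, and with it Assertions 1 and 2.

**6.** Let us add three remarks.

Assertion 2 can be expressed in terms of abelian integrals. The Jacobian of the curve $y^2=x^5-1$ is simple and has complex multiplication by the fifth cyclotomic field, with eigendifferentials $dx/y$ and $x\,dx/y$. Suppose that two points $P,Q$ of the curve satisfy
$$\int_\infty^P\frac{dx}{y}+\int_\infty^Q\frac{dx}{y}=\alpha,\qquad \int_\infty^P\frac{x\,dx}{y}+\int_\infty^Q\frac{x\,dx}{y}=0,$$
with the same paths in both equations and with $\alpha\ne0$ algebraic. Then $x(P)$ and $x(Q)$ are algebraically independent.

Assertion 4 also contains a measure of simultaneous approximation. Let $y\in G_0(\overline{\mathbb Q})$ be close to $\theta$ and have degree at most $\delta$ over $k$. Then $\nu(y,W)\ge1/\delta$ for $W=-\log|y-\theta|$. Taking $D=\lceil(2c_4\delta)^{1/g}\rceil$ in (16), we find
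$$\log|y-\theta|\ge-c_6\,\delta^{1+1/g}h(y)-O_\delta(1).$$

Finally, it is instructive to compare the argument with the theory of $E$-functions [8]. There the $s$th Taylor coefficient has size about $1/s!$ and denominator about $s!$. In our case (3) gives the size $(s!)^{-1/2}$ after multiplication by a power of $\Theta$, while (6) gives the denominator $(s!)^{1/2+o(1)}$ before this multiplication. The two estimates apply to the same determinant because multiplication by $\Theta$ does not change a leading coefficient. For an elliptic curve over $\mathbb Q$ without complex multiplication, the supersingular primes have density zero, condition (B) fails, and this balance is lost. The present proof says nothing about that case, nor about adjoining exponentials to the numbers of Assertion 1.

### References

[1] Th. Schneider, Arithmetische Untersuchungen elliptischer Integrale, *Math. Ann.* **113** (1937), 1–13.

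[2] G. V. Chudnovsky, Algebraic independence of the values of elliptic function at algebraic points, *Invent. Math.* **61** (1980), 267–290.

[3] P. Philippon, Variétés abéliennes et indépendance algébrique II, *Invent. Math.* **72** (1983), 389–405.

[4] G. Wüstholz, Über das Abelsche Analogon des Lindemannschen Satzes I, *Invent. Math.* **72** (1983), 363–388.

[5] C. Bertolin and M. Waldschmidt, Variations on Schanuel's Conjecture for elliptic and quasi-elliptic functions I: the split case, arXiv:2504.14048.

[6] K. Senthil Kumar, On the values of Weierstrass zeta and sigma functions (with an appendix by D. Masser), *Acta Arith.* **208** (2023), 285–294.

[7] C. Bertolin, Algebraic independence of the exponential and Weierstrass $\wp$-functions, arXiv:2609.15294.

[8] C. L. Siegel, Über einige Anwendungen diophantischer Approximationen, *Abh. Preuss. Akad. Wiss., Phys.-Math. Kl.* (1929), no. 1.

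[9] N. M. Katz, Divisibilities, congruences, and Cartier duality, *J. Fac. Sci. Univ. Tokyo, Sect. IA* **28** (1981), 667–678.

[10] D. V. Chudnovsky and G. V. Chudnovsky, Applications of Padé approximations to the Grothendieck conjecture on linear differential equations, *Lecture Notes in Math.* **1135** (1985), 52–100.

[11] J.-B. Bost, Algebraic leaves of algebraic foliations over number fields, *Publ. Math. IHÉS* **93** (2001), 161–221.

[12] M. Herblot, Algebraic points on meromorphic curves, arXiv:1204.6336.

[13] M. Laurent, Sur quelques résultats récents de transcendance, *Astérisque* **198–200** (1991), 209–230.

[14] D. Roy and M. Waldschmidt, Simultaneous approximation and algebraic independence, *Ramanujan J.* **1** (1997), 379–430.

[15] S. Zhang, Positive line bundles on arithmetic varieties, *J. Amer. Math. Soc.* **8** (1995), 187–221, Theorem 5.2; Small points and adelic metrics, *J. Algebraic Geom.* **4** (1995), 281–300, Theorem 1.10.

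[16] J.-P. Serre, Quelques propriétés des groupes algébriques commutatifs, Appendix II to M. Waldschmidt, *Nombres transcendants et groupes algébriques*, Astérisque **69–70** (1979).

[17] A. M. Perelomov, On the completeness of a system of coherent states, *Theor. Math. Phys.* **6** (1971), 156–164.

[18] P. Philippon, Lemmes de zéros dans les groupes algébriques commutatifs, *Bull. Soc. Math. France* **114** (1986), 355–383.
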